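\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\mathrm{dist}}

\title{Normed Planes and Weighted Grids: Bounded Additive Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is \emph{uniform} if its degrees are bounded and its edge lengths lie between two positive constants. Burago and Ivanov (2015) asked which Riemannian and Finsler manifolds can be approximated by a uniform graph up to an additive constant, and proved that the Euclidean plane is one of them. Their construction exploits the smoothness of the Euclidean norm. Many natural norms, such as the stable norms of periodic metrics, have corners in a dense set of directions.

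We settle the question for all normed planes. For every norm on $\R^2$, the square grid spanned by a suitable basis admits edge weights in $[0,2]$ such that the shortest path distance and the norm differ by at most an absolute constant. No smoothness or strict convexity is assumed. It follows that every normed plane, and the universal cover of every closed Riemannian surface, is approximable by a uniform graph. It also follows that every planar norm is the time constant of an ergodic first passage percolation with bounded fluctuations. The main tool is a rounding scheme that turns an arbitrary probability measure on an interval into a sequence of points that integrates all functions $\alpha\mapsto|t-\alpha|$ with uniformly bounded remainder. Our results do not cover norms in dimensions $d\geq 3$.
\end{abstract}

\section{Introduction}\label{sec:intro}

For a graph with nonnegative edge weights $w$, let $\dist_w(p,q)$ denote the infimum of the weights of all $pq$-paths. It is easy to approximate a norm on $\R^2$ within a factor of $1+\varepsilon$ by a graph of bounded degree: join each lattice point to all lattice points in a large ball around it. The additive error of such a graph typically grows linearly with the distance. In this paper we ask for an additive error that does not grow at all. A periodic graph cannot achieve this unless the unit ball is a polygon, so the edge weights have to encode the norm in an aperiodic way.

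\subparagraph{Uniform graphs.}
Following Burago and Ivanov~\cite{BI15}, we call a metric graph \emph{uniform} if its degrees are bounded and its edge lengths lie between two positive constants. A metric space is \emph{approximable} if it is at finite Gromov--Hausdorff distance from a uniform graph. Burago and Ivanov proved that the Euclidean plane is approximable, and so is every Gromov hyperbolic geodesic space of bounded geometry. They posed the problem of deciding which complete Riemannian or Finsler manifolds are approximable. Normed spaces are the flat case of this problem. Related questions on graph distance and Euclidean distance go back to Pach, Pollack, and Spencer~\cite{PPS90}.

\subparagraph{Weighted grids.}
One may also fix the graph to be the square grid on $\Z^2$, and choose only the weights. Cai et al.~\cite{CCDFPS25} studied this version for the Euclidean norm, and obtained additive error $O(D^{8/9})$ for points at distance $D$. For general norms, H\"aggstr\"om and Meester~\cite{HM95} constructed stationary ergodic weights that realize any prescribed norm asymptotically, that is, with error $o(D)$.

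\subparagraph{Norms with corners.}
Non-smooth norms cannot be avoided even if one only cares about smooth surfaces. Burago~\cite{Bur92} showed that a $\Z^2$-periodic Riemannian metric on $\R^2$ differs by at most an additive constant from a norm, called its \emph{stable norm}. This norm has a corner in a rational direction unless the torus is foliated by shortest closed geodesics in that direction~\cite{Ban94}.

\begin{table}[htbp]
\centering
\begin{tabular}{|l|l|c|c|}
\hline
Norm on $\R^2$ & Graph & Additive error & Reference\\
\hline
Euclidean & uniform & $O(1)$ & \cite{BI15}\\
Euclidean & weighted grid & $O(D^{8/9})$ & \cite{CCDFPS25}\\
arbitrary & grid with ergodic weights & $o(D)$ & \cite{HM95}\\
\hline
arbitrary & weighted grid & $O(1)$ & Theorem~\ref{thm:grid}\\
arbitrary & uniform & $O(1)$ & Theorem~\ref{thm:uniform}\\
arbitrary & grid with ergodic weights & $O(1)$ & Theorem~\ref{thm:fpp}\\
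\hline
\end{tabular}
\caption{Earlier bounds (top) and new bounds (bottom) for points at distance $D$.}\label{tab:results}
\end{table}

\subparagraph{Our Contribution.}
We achieve bounded additive error for every norm in the plane; see Table~\ref{tab:results}. A norm on $\R^2$ is \emph{normalized} if
\begin{equation}\label{eq:normalized}
\max\{|x|,|y|\}\leq \|(x,y)\|\leq |x|+|y| \qquad\text{for all } (x,y)\in\R^2 .
\end{equation}
Every norm is normalized in a suitable basis (Section~\ref{sec:pre}). Our main result is the following.

\begin{theorem}\label{thm:grid}
For every normalized norm on $\R^2$, there is a weighting $w$ of the edges of the square grid, with values in $[0,2]$, such that
\[
\big|\dist_w(p,q)-\|q-p\|\big|\leq 176\qquad\text{for all } p,q\in\Z^2 .
\]
Moreover, any two vertices are joined by a shortest path that is monotone in both coordinates.
\end{theorem}

We have not tried to optimize the constant. In Section~\ref{sec:apps}, we derive three consequences.

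\begin{theorem}\label{thm:uniform}
Every normed plane is approximable by a uniform graph. The bounds on the degrees, on the edge lengths, and on the additive error do not depend on the norm.
\end{theorem}

\begin{corollary}\label{cor:surfaces}
The universal cover of every closed Riemannian surface is approximable by a uniform graph.
\end{corollary}

\begin{theorem}\label{thm:fpp}
For every norm on $\R^2$, normalized or not, there are a constant $C$ and a stationary ergodic random weighting $w$ of the square grid on $\Z^2$, with values in $[0,C]$, such that almost surely $\big|\dist_w(p,q)-\|q-p\|\big|\leq C$ for all $p,q\in\Z^2$.
\end{theorem}

The proof of Theorem~\ref{thm:grid} has two parts. First, we assign a number to each diagonal of the grid, in both diagonal directions, and compute all distances exactly (Section~\ref{sec:paths}). The idea of stacking layers with varying parameters, and analyzing them by convex duality, is due to Burago and Ivanov~\cite{BI15}. Our shortest paths turn according to the ranks of the diagonals that they cross, as do the consistent digital segments of Christ, P\'alv\"olgyi, and Stojakovi\'c~\cite{CPS12}.

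Second, we choose the numbers so that every block of consecutive diagonals imitates the distribution of slopes of the norm (Section~\ref{sec:sequences}). For the Euclidean norm, an irrational rotation supplies the parameters of the layers~\cite{BI15}. For general norms, it is not enough to apply the quantile function of the distribution to one fixed equidistributed sequence. Indeed, for distributions with two atoms the resulting error is the ordinary discrepancy of that sequence, which is unbounded~\cite{Sch72}. We therefore adapt the sequence to the norm. We determine its terms one binary digit at a time, and use two-way rounding~\cite{Knu95} to make the errors at each digit nearly cancel.

\section{Preliminaries}\label{sec:pre}

We write $z_+=\max\{z,0\}$. A \emph{range} is a finite set of consecutive integers. For a Borel probability measure $\mu$ on $[-1,1]$, let
\[
G_\mu(t)=\int |t-\alpha|\,d\mu(\alpha).
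\]

Given a norm on $\R^2$, choose unit vectors $e_1,e_2$ that maximize $|\det(e_1,e_2)|$ (an Auerbach basis). If $v=xe_1+ye_2$ is a unit vector, then $|x|=|\det(v,e_2)|/|\det(e_1,e_2)|\leq 1$, and likewise $|y|\leq 1$. Together with the triangle inequality, this shows that the norm is normalized in the basis $e_1,e_2$.

\subparagraph{Slope Distributions.}
For a normalized norm, consider the convex functions
\[
f(\lambda)=\|(\lambda,1-\lambda)\| \qquad\text{and}\qquad \bar f(\lambda)=\|(\lambda,\lambda-1)\|,\qquad \lambda\in[0,1].
\]
By \eqref{eq:normalized}, both functions equal $1$ at the endpoints and are at least $\max\{\lambda,1-\lambda\}$. Hence they are $1$-Lipschitz, and their derivatives are nondecreasing and defined almost everywhere. The \emph{slope distributions} $\mu$ and $\nu$ of the norm are the distributions of $f'(\lambda)$ and $\bar f'(\lambda)$, respectively, for a uniformly random $\lambda\in[0,1]$. Both are probability measures on $[-1,1]$ with mean $0$. The norm can be recovered from them as follows.

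\begin{lemma}\label{lem:dual}
Let $X,Y\geq 0$ and $n=X+Y$. Then
\[
\|(X,Y)\|=\max_{t\in[-1,1]}\left(n+\frac{t\,(X-Y)}{2}-\frac n2\,G_\mu(t)\right).
\]
\end{lemma}
\begin{proof}
We may assume $n>0$. Put $\lambda=X/n$, so that $\|(X,Y)\|=nf(\lambda)$. For every $t$, we have
\[
G_\mu(t)=\int_0^1|t-f'|\;\geq\;\int_0^\lambda (t-f')+\int_\lambda^1 (f'-t)\;=\;t\,(2\lambda-1)+2-2f(\lambda).
\]
Since $f'$ is nondecreasing, some $t\in[-1,1]$ satisfies $f'\leq t$ almost everywhere on $(0,\lambda)$ and $f'\geq t$ almost everywhere on $(\lambda,1)$. Equality holds for this $t$. Multiplying by $n/2$ and rearranging gives the claim.
\end{proof}

\subparagraph{Two-Way Rounding.}
The next lemma is a variant of Knuth's two-way rounding~\cite{Knu95}. We include the standard network flow proof.

\begin{lemma}\label{lem:round}
Let $\theta_1,\ldots,\theta_N\in[0,1]$, and let $\mathcal A$ and $\mathcal B$ be two partitions of a set $U\subseteq\{1,\ldots,N\}$. Then there are $\xi_j\in\{0,1\}$, for $j\in U$, such that
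\[
\Big|\sum_{j\in S,\ j\leq n}(\xi_j-\theta_j)\Big|<1\qquad\text{for all } S\in\mathcal A\cup\mathcal B \text{ and all } n .
\]
\end{lemma}
\begin{proof}
Form a directed graph with a node $o$, and two nodes $u_j,v_j$ for each $j\in U$. Send $\theta_j$ units of flow along an arc $u_j\to v_j$. For each class $\{j_1<\cdots<j_r\}\in\mathcal A$, add the path $o\to u_{j_r}\to\cdots\to u_{j_1}$, where the arc entering $u_{j_i}$ carries $\theta_{j_1}+\cdots+\theta_{j_i}$. For each class $\{j_1<\cdots<j_r\}\in\mathcal B$, add the path $v_{j_1}\to\cdots\to v_{j_r}\to o$, where the arc leaving $v_{j_i}$ carries $\theta_{j_1}+\cdots+\theta_{j_i}$.

This is a circulation. By the integrality theorem for network flows, there is an integral circulation in which the value on each arc is the floor or the ceiling of its original value. Let $\xi_j$ be its value on $u_j\to v_j$. By flow conservation, each nonempty sum in the statement is the change of the value on a single arc.
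\end{proof}

\section{Reduction to Balanced Sequences}\label{sec:redux}

In this section we define the weighting, state two lemmas, and deduce Theorem~\ref{thm:grid} from them.

\begin{definition}[Balanced sequence]
Let $\mu$ be a probability measure on $[-1,1]$. A sequence $(a_j)_{j\in\Z}$ in $[-1,1]$ is \emph{$\Delta$-balanced for $\mu$} if for every range $J$ and every $t\in[-1,1]$,
\[
\Big|\sum_{j\in J}|t-a_j|-|J|\,G_\mu(t)\Big|\leq\Delta .
\]
\end{definition}

\begin{lemma}\label{lem:balanced}
Every Borel probability measure on $[-1,1]$ has a $176$-balanced sequence.
\end{lemma}

\begin{definition}[Diagonal weighting]
Let $a=(a_j)_{j\in\Z}$ and $b=(b_j)_{j\in\Z}$ be sequences in $[-1,1]$. The \emph{diagonal weighting} $w_{a,b}$ of the square grid assigns the weight
\begin{align*}
1+\tfrac12\,(a_{x+y}+b_{x-y}) &\quad\text{to the edge between $(x,y)$ and $(x+1,y)$, and}\\
1-\tfrac12\,(a_{x+y}+b_{x-y-1}) &\quad\text{to the edge between $(x,y)$ and $(x,y+1)$.}
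\end{align*}
\end{definition}

All weights lie in $[0,2]$. The reflection $(x,y)\mapsto(x,-y)$ carries $w_{a,b}$ to $w_{b,a}$. For a point $p=(x,y)$, we write $\ell(p)=x+y$ and $m(p)=x-y$. Let $B:\Z\to\R$ be a function with $B(j+1)-B(j)=b_j$ for all $j$.

\begin{lemma}\label{lem:distance}
Let $w=w_{a,b}$, and let $p,q\in\Z^2$ with $q-p=(X,Y)$ and $X,Y\geq 0$. Put $n=X+Y$ and $J=\{\ell(p),\ldots,\ell(q)-1\}$. Then
\[
\dist_w(p,q)=\max_{t\in[-1,1]}\Big(n+\frac{t\,(X-Y)}{2}-\frac12\sum_{j\in J}|t-a_j|\Big)+\frac{B(m(q))-B(m(p))}{2},
\]
and this distance is attained by a path that only moves right and up.
\end{lemma}

Lemma~\ref{lem:distance} is proved in Section~\ref{sec:paths}, and Lemma~\ref{lem:balanced} in Section~\ref{sec:sequences}.

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Let $\mu$ and $\nu$ be the slope distributions of the norm, and let $\Delta=176$. By Lemma~\ref{lem:balanced}, there are $\Delta$-balanced sequences $a$ for $\mu$ and $b$ for $\nu$. We use the weighting $w=w_{a,b}$.

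Let $q-p=(X,Y)$. After exchanging $p$ and $q$ if necessary, we have $X\geq 0$. Reflecting both the norm and the grid in the $x$-axis exchanges $\mu$ with $\nu$, and $a$ with $b$. We may therefore also assume $Y\geq 0$.

Compare Lemmas~\ref{lem:dual} and~\ref{lem:distance}. Since $|J|=n$ and $a$ is $\Delta$-balanced for $\mu$, the two expressions being maximized differ by at most $\Delta/2$ for every $t$. Hence their maxima differ by at most $\Delta/2$.

It remains to bound the last term in Lemma~\ref{lem:distance}. As $\nu$ has mean $0$, we have $G_\nu(1)=1$. The balance condition for $b$ at $t=1$ thus reads $|\sum_{j\in J'}b_j|\leq\Delta$ for every range $J'$. Consequently $|B(m(q))-B(m(p))|\leq\Delta$, and the total error is at most $\Delta/2+\Delta/2=\Delta$. Lemma~\ref{lem:distance} also provides a monotone shortest path.
\end{proof}

\section{Shortest Paths in Diagonal Weightings}\label{sec:paths}

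We prove Lemma~\ref{lem:distance} with a family of potential functions. Each potential bounds the weight of all paths from below, including paths that are not monotone.

For $t\in[-1,1]$, let $\Phi_t:\Z\to\R$ satisfy $\Phi_t(j+1)-\Phi_t(j)=1-\frac12|t-a_j|$, and define
\[
u_t(p)=\Phi_t(\ell(p))+\frac{t\,m(p)}{2}+\frac{B(m(p))}{2}.
\]
We direct each edge $e$ of the grid to the right or upward. The \emph{level} of $e$ is the value of $\ell$ at its tail, and $\delta_t(e)$ is the value of $u_t$ at its head minus the value at its tail.

\begin{lemma}\label{lem:potential}
For every $t\in[-1,1]$ and every edge $e$, we have $|\delta_t(e)|\leq w(e)$. If $e$ has level $j$, then $\delta_t(e)=w(e)$ whenever $e$ is horizontal and $a_j\leq t$, or $e$ is vertical and $a_j\geq t$.
\end{lemma}
\begin{proof}
Let $(x,y)$ be the tail of $e$, and put $\alpha=a_{x+y}$.

\smallskip\noindent\textbf{Case 1: $e$ is horizontal.}
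With $\beta=b_{x-y}$, we have $w(e)=1+\frac12(\alpha+\beta)$ and $\delta_t(e)=1-\frac12|t-\alpha|+\frac12(t+\beta)$. Therefore
\[
w(e)-\delta_t(e)=(\alpha-t)_+\qquad\text{and}\qquad w(e)+\delta_t(e)=2+\min\{t,\alpha\}+\beta .
\]

\noindent\textbf{Case 2: $e$ is vertical.}
With $\beta=b_{x-y-1}$, we have $w(e)=1-\frac12(\alpha+\beta)$ and $\delta_t(e)=1-\frac12|t-\alpha|-\frac12(t+\beta)$. Therefore
\[
w(e)-\delta_t(e)=(t-\alpha)_+\qquad\text{and}\qquad w(e)+\delta_t(e)=2-\max\{t,\alpha\}-\beta .
\]
All four quantities are nonnegative, because $t,\alpha,\beta\in[-1,1]$. The formulas for $w(e)-\delta_t(e)$ give the equality cases.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:distance}]
The right-hand side of the claimed identity equals $\max_t\,(u_t(q)-u_t(p))$. By Lemma~\ref{lem:potential}, every $pq$-path has weight at least $u_t(q)-u_t(p)$ for every $t\in[-1,1]$.

For the converse, let $J_0\subseteq J$ consist of $X$ indices with the smallest values $a_j$, with ties broken arbitrarily. Choose $t\in[-1,1]$ such that $a_j\leq t$ for $j\in J_0$, and $a_j\geq t$ for $j\in J\setminus J_0$. Starting at $p$, take $n$ steps as follows: from a vertex $v$, move right if $\ell(v)\in J_0$, and move up otherwise. This path makes $X$ steps to the right and $Y$ steps up, so it ends at $q$. By Lemma~\ref{lem:potential}, each of its edges satisfies $w(e)=\delta_t(e)$. Its weight is thus $u_t(q)-u_t(p)$.
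\end{proof}

\section{Construction of Balanced Sequences}\label{sec:sequences}

We begin with a finite version of Lemma~\ref{lem:balanced}. Think of each term of the sequence as an undecided sample from $\mu$. In round $k$ we decide one more binary digit of every term. Rounding each of the $2^k$ dyadic cells separately would only bound the error of a round by a constant. We obtain a geometrically decreasing bound by also balancing groups of cells whose errors have almost the same effect.

\begin{lemma}\label{lem:finite}
For every Borel probability measure $\mu$ on $[-1,1]$ and every $N$, there are $a_1,\ldots,a_N\in[-1,1]$ such that
\[
\Big|\sum_{j=1}^{n}|t-a_j|-n\,G_\mu(t)\Big|\leq 88\qquad\text{for all } n\leq N \text{ and } t\in[-1,1].
\]
\end{lemma}
\begin{proof}
For $k\geq 0$, partition $[-1,1]$ into $2^k$ intervals of length $h_k=2^{1-k}$, called the \emph{cells of depth $k$}. Each cell contains its left endpoint, and the last cell also contains $1$. For a cell $I$ with $\mu(I)>0$, let $\mu_I$ be $\mu$ conditioned on $I$, and abbreviate $G_I=G_{\mu_I}$.

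For each index $j$, we construct nested cells $I_0(j)\supset I_1(j)\supset\cdots$ of positive measure, where $I_k(j)$ has depth $k$. We start with $I_0(j)=[-1,1]$, and keep track of the sums
\[
F_k(n,t)=\sum_{j=1}^n G_{I_k(j)}(t).
\]
Note that $F_0(n,t)=n\,G_\mu(t)$.

\smallskip\noindent\textbf{Recursive Construction.}
Assume that the cells $I_k(j)$ have been chosen, and write $h=h_k$. Denote by $I^-$ and $I^+$ the left and right halves of a cell $I$ of depth $k$. We call $I$ \emph{active} if both halves have positive measure. If $I_k(j)$ is not active, let $I_{k+1}(j)$ be its half of positive measure. In this case $G_{I_{k+1}(j)}=G_{I_k(j)}$.

For an active cell $I$, define
\[
\theta_I=\frac{\mu(I^-)}{\mu(I)},\qquad D_I=G_{I^-}-G_{I^+},\qquad g_I=\int\alpha\,d\mu_{I^+}(\alpha)-\int\alpha\,d\mu_{I^-}(\alpha)\in(0,h].
\]
Since $\alpha\mapsto|t-\alpha|$ is $1$-Lipschitz, and is affine on each side of $t$, we have
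\begin{equation}\label{eq:D}
|D_I(t)|\leq h \text{ for all } t,\qquad D_I(t)=g_I \text{ for } t\geq\sup I,\qquad D_I(t)=-g_I \text{ for } t\leq\inf I .
\end{equation}

Let $s=\lceil 2^{k/3}\rceil$. As $s^3\geq 2^k$, we can divide the cells of depth $k$ into at most $s$ \emph{blocks}, each consisting of at most $s^2$ consecutive cells. The \emph{type} of an active cell $I$ is the integer $\tau=\lceil s\,g_I/h\rceil\in\{1,\ldots,s\}$. It satisfies
\begin{equation}\label{eq:type}
\Big|g_I-\frac{\tau h}{s}\Big|\leq\frac hs .
\end{equation}
A \emph{group} is the set of all active cells of one type in one block. There are at most $s^2$ groups.

Let $U$ be the set of indices $j$ for which $I_k(j)$ is active, and put $\theta_j=\theta_{I_k(j)}$ for $j\in U$. Let $\mathcal A$ partition $U$ according to the cell $I_k(j)$, and let $\mathcal B$ partition $U$ according to the group of that cell. Lemma~\ref{lem:round} yields numbers $\xi_j\in\{0,1\}$. We let $I_{k+1}(j)$ be the left half of $I_k(j)$ if $\xi_j=1$, and the right half otherwise.

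\smallskip\noindent\emph{Error analysis for one round.}
Fix $n\leq N$ and $t\in[-1,1]$. For an active cell $I$, let
\[
e_I=\sum_{j\leq n,\ I_k(j)=I}(\xi_j-\theta_I).
\]
Lemma~\ref{lem:round} guarantees that
\begin{equation}\label{eq:e}
|e_I|<1 \text{ for every active cell } I,\qquad \Big|\sum_{I\in\Gamma}e_I\Big|<1 \text{ for every group } \Gamma .
\end{equation}
We have $G_I=\theta_IG_{I^-}+(1-\theta_I)G_{I^+}$. So if $I_k(j)=I$ is active, then $G_{I_{k+1}(j)}-G_I=(\xi_j-\theta_I)\,D_I$. Summing over $j\leq n$, we obtain
\[
F_{k+1}(n,t)-F_k(n,t)=\sum_{I\text{ active}}e_I\,D_I(t).
\]

Exactly one block has a cell that contains $t$. By \eqref{eq:D} and \eqref{eq:e}, the cells of this block contribute at most $s^2h$ in absolute value. Now let $\Gamma$ be a group of type $\tau$ in any other block. All of its cells lie on the same side of $t$. Hence \eqref{eq:D}, \eqref{eq:type}, and \eqref{eq:e} give
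\[
\Big|\sum_{I\in\Gamma}e_I\,D_I(t)\Big|=\Big|\sum_{I\in\Gamma}e_I\,g_I\Big|
\leq\frac{\tau h}{s}\,\Big|\sum_{I\in\Gamma}e_I\Big|+\frac hs\sum_{I\in\Gamma}|e_I|
\leq h+\frac hs\,|\Gamma| .
\]
There are at most $s^2$ groups, and together they contain at most $2^k$ cells. Using $h=2^{1-k}$ and $2^{k/3}\leq s\leq 2\cdot 2^{k/3}$, we conclude that
\begin{equation}\label{eq:round}
|F_{k+1}(n,t)-F_k(n,t)|\leq h\Big(2s^2+\frac{2^k}{s}\Big)\leq 2^{1-k}\cdot 9\cdot 2^{2k/3}=18\cdot 2^{-k/3}.
\end{equation}

\smallskip\noindent\emph{Total error.}
Let $a_j$ be the common point of the closures of the cells $I_k(j)$, $k\geq 0$. Then $\big|G_{I_k(j)}(t)-|t-a_j|\big|\leq h_k$, and so $F_k(n,t)\to\sum_{j\leq n}|t-a_j|$ as $k\to\infty$. By \eqref{eq:round}, this limit differs from $F_0(n,t)=n\,G_\mu(t)$ by at most $18/(1-2^{-1/3})<88$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:balanced}]
For each $M$, apply Lemma~\ref{lem:finite} with $N=2M+1$, and shift the indices to $\{-M,\ldots,M\}$. Every range in this set is the difference of two prefixes, so it satisfies the balance condition with $\Delta=176$. By a diagonal argument, there is a subsequence of values of $M$ along which the $j$th term converges for every $j\in\Z$. For a fixed range $J$ and a fixed $t$, the balance condition is a closed condition on finitely many terms. It therefore holds for the limit sequence.
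\end{proof}

\section{Uniform Graphs, Surfaces, and Percolation}\label{sec:apps}

\subsection{Uniform Graphs}

The weights in Theorem~\ref{thm:grid} may be arbitrarily close to zero. We remove this defect by using longer edges.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Choose coordinates in which the norm is normalized, and let $w$ be the weighting in Theorem~\ref{thm:grid}. Put $\Delta=176$ and $L=4\Delta$, and denote by $|\cdot|_1$ the $L_1$-norm. We define a graph $H$ on $\Z^2$ by joining $p$ and $q$ with an edge of length $\dist_w(p,q)$ whenever $L\leq|q-p|_1<2L$.

\smallskip\noindent\emph{Uniformity.}
The degrees of $H$ are $O(L^2)$. For every edge $pq$, we have $\|q-p\|\geq L/2=2\Delta$ by \eqref{eq:normalized}, so its length is at least $\Delta$. Its length is at most $4L$, since $w\leq 2$.

\smallskip\noindent\emph{Error analysis.}
The triangle inequality gives $\dist_H\geq\dist_w$. If $|q-p|_1\geq L$, take a monotone shortest $pq$-path in the grid, and cut it into subpaths that each have at least $L$ and fewer than $2L$ edges. By monotonicity, the endpoints of each subpath are adjacent in $H$. Hence $\dist_H(p,q)=\dist_w(p,q)$, which is within $\Delta$ of $\|q-p\|$.

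If $|q-p|_1<L$, let $v=p+(2L,0)$. Then $|v-p|_1=2L$ and $L<|v-q|_1<3L$, so the previous case gives $\dist_H(p,q)\leq 4L+6L$. Since $\|q-p\|<L$, the error is at most $10L$.

Finally, every point of the normed plane is within distance $1$ of $\Z^2$, and every point of the metric graph $H$ is within distance $2L$ of a vertex. The Gromov--Hausdorff distance between the two spaces is thus bounded by an absolute constant.
\end{proof}

\subsection{Covers of Closed Surfaces}

We use two published results. Burago~\cite{Bur92} proved that for the distance function $d$ of any $\Z^2$-periodic Riemannian metric on $\R^2$, there are a norm and a constant $C$ such that $|d(p,q)-\|q-p\||\leq C$ for all $p,q\in\R^2$. Burago and Ivanov~\cite{BI15} proved that every Gromov hyperbolic geodesic space of bounded geometry is approximable.

\begin{proof}[Proof of Corollary~\ref{cor:surfaces}]
Let $\chi$ be the Euler characteristic of the surface. If $\chi>0$, the universal cover is compact, and a single edge approximates it. If $\chi<0$, the universal cover is quasi-isometric to the hyperbolic plane and has a cocompact group of isometries. It is therefore Gromov hyperbolic and has bounded geometry, so the theorem of Burago and Ivanov applies. If $\chi=0$, the surface is finitely covered by a torus. By Burago's theorem, its universal cover is at finite Gromov--Hausdorff distance from a normed plane, which is approximable by Theorem~\ref{thm:uniform}.
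\end{proof}

\subsection{Ergodic Weights on the Standard Lattice}

\begin{proof}[Proof of Theorem~\ref{thm:fpp}]
In this proof, constants may depend on the norm. Let $e_1,e_2$ be a basis in which the norm is normalized, and let $w_0$ be the weighting that Theorem~\ref{thm:grid} provides in these coordinates. We first draw an enlarged copy of this skew grid inside the standard grid.

\smallskip\noindent\emph{A deterministic weighting.}
Let $1\leq r<R$ be constants, to be chosen below. For $p=(x,y)\in\Z^2$, put $z_p=R\,(xe_1+ye_2)$, and let the \emph{box} $Q_p$ consist of the points of $\Z^2$ within $L_\infty$-distance $r$ of $z_p$. For each grid edge $pq$, choose a simple path $P_{pq}$ in the standard grid from $Q_p$ to $Q_q$ that stays within Euclidean distance $2$ of the segment $z_pz_q$, and has no interior vertex in $Q_p\cup Q_q$.

The four segments at $z_p$ have the fixed directions $\pm e_1$ and $\pm e_2$. So for a large enough $r$, their $2$-neighborhoods share no lattice point outside $Q_p$. We then take $R$ so large that the boxes are disjoint, each path avoids all boxes except those at its ends, and paths of nonadjacent grid edges are disjoint.

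The \emph{skeleton} $\Sigma$ consists of these paths and of all edges within a box. We give weight $0$ to the edges within a box, and distribute the weight $R\,w_0(pq)$ evenly along $P_{pq}$. Contracting the boxes turns $\Sigma$ into a subdivision of the grid with weights $R\,w_0$. Every vertex of $\Sigma$ is within distance $2R$ in $\Sigma$ from some box $Q_p$, and within bounded norm distance from the corresponding point $z_p$. By Theorem~\ref{thm:grid}, there is a constant $C_1$ such that
\[
\big|\dist_\Sigma(u,v)-\|v-u\|\big|\leq C_1\qquad\text{for all vertices } u,v \text{ of }\Sigma .
\]

Give all remaining edges of the standard grid the weight $W=C_1+\max\{\|(1,0)\|,\|(0,1)\|\}$. A path of $i\geq 1$ such edges between two vertices $u,v$ of $\Sigma$ has weight $iW\geq\|v-u\|+C_1\geq\dist_\Sigma(u,v)$. Hence these edges do not change the distances between vertices of $\Sigma$. Every point of $\Z^2$ is a bounded number of edges away from $\Sigma$. Consequently, for some constant $C$, the resulting weighting $w$ takes values in $[0,C]$ and satisfies
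\begin{equation}\label{eq:final}
\|q-p\|-C\leq\dist_w(p,q)\leq\|q-p\|+C\qquad\text{for all } p,q\in\Z^2 .
\end{equation}

\smallskip\noindent\emph{An ergodic weighting.}
Let $\Omega$ be the set of all weightings with values in $[0,C]$ that satisfy \eqref{eq:final}. It is nonempty and invariant under translations. We claim that it is closed in the product topology. The lower bound in \eqref{eq:final} is a family of closed conditions, one for each path. Given the lower bound, every $pq$-path of weight at most $\|q-p\|+C+1$ stays within norm distance $\|q-p\|+2C+1$ of $p$. So the upper bound states that one of finitely many fixed simple paths has weight at most $\|q-p\|+C$, which is again a closed condition.

Thus $\Omega$ is a compact metrizable space with a continuous action of the abelian group $\Z^2$. Its invariant probability measures form a nonempty compact convex set, and any extreme point of this set is ergodic. A weighting drawn from such a measure has the required properties.
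\end{proof}

\section{Conclusion and Outlook}\label{sec:cons}

We have shown that every normed plane is within bounded additive error of a weighted grid and of a uniform graph. This answers the question of Burago and Ivanov for normed planes and for universal covers of closed Riemannian surfaces.

Our proof does not extend to arbitrary norms in dimensions $d\geq 3$. Lemma~\ref{lem:dual} rests on the fact that a convex function of one variable is, up to an affine term, a mixture of the functions $|t-\alpha|$, each of which can be realized by one layer of the grid. Convex functions of several variables admit no such decomposition into pieces of bounded complexity. Is every finite-dimensional normed space approximable nonetheless?

The construction also uses infinitely many different edge weights in general. We do not know whether finitely many weights suffice for every normed plane, or whether all edges can have the same length.

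\end{document}
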